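# Sharp decay and scattering for the two-dimensional Zakharov system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove scattering for the Cauchy problem of the Zakharov system on $\mathbb R^2$, for small localized Schrödinger data and localized finite-energy wave data of any size. No symmetry or Fourier support condition is imposed. The Schrödinger component decays at the linear rate $t^{-1}$, and both components converge to free waves in the energy space. We also show that localization cannot be dropped: there are solitary waves that are arbitrarily small in every unweighted Sobolev space.

## 1. Introduction

We consider the Zakharov system

$$
i\partial_tu+\tfrac12\Delta u=nu,\qquad \partial_t^2n-\Delta n=\Delta|u|^2,\qquad (u,n,\partial_tn)|_{t=0}=(u_0,n_0,n_1), \tag{Z}
$$

where $u$ is complex valued and $n$ is real valued. Any other sound speed reduces to this one by scaling. Put $N=n+i|\nabla|^{-1}\partial_tn$, so that

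$$
\partial_tN=-i|\nabla|N-i|\nabla||u|^2. \tag{1.1}
$$

The energy space is $(u,N)\in H^1\times L^2$.

### Previous results

In dimension four, small-data scattering is due to Bejenaru, Guo, Herr and Nakanishi [2], and scattering below the ground state to Candy and Nakanishi [4]. In dimension three, small-data scattering was proved by Guo and Nakanishi for radial data [12], by Hani, Pusateri and Shatah for localized data [13], and by Guo, Lee, Nakanishi and Wang for data with angular regularity [11].

In dimension two, a free wave decays only like $t^{-1/2}$. For free solutions, $\|nu\|_{L^2}$ is in general of the non-integrable size $t^{-1}$. The best results known to us are the following.

- Solutions of small mass are global (Added–Added [1], Bourgain–Colliander [3]), with polynomial bounds on Sobolev norms (Colliander–Staffilani [6]). These results give no decay.
- Ginibre and Velo [10] solved the *final-state* problem for small Schrödinger data, provided the asymptotic wave is identically zero.
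- Rialland [17] constructed travelling waves of small speed.

Scattering results are available for the two-dimensional Klein–Gordon–Zakharov system; see Dong–Guo–Li [7]. For (Z), Candy and Nakanishi wrote in June 2026 [4, §1]:

> "It remains an open problem to prove small data scattering in the whole energy space or any translation-invariant space when $d=3$, and in fact in any function space for $d\le 2$."

### New results

We settle this problem for $d=2$. Set

$$
\|u_0\|_\Sigma=\sum_{|\alpha|+|\beta|\le3}\|x^\alpha\partial^\beta u_0\|_{L^2}.
$$

**Theorem 1.** *Let $0<\delta\le10^{-4}$ and $M\ge1$. There are $\varepsilon_0,C>0$, depending only on $\delta$ and $M$, with the following property. Suppose that, on $\mathbb R^2$,*

$$
\|\langle x\rangle^2n_0\|_{H^1}+\|\langle x\rangle^3n_1\|_{L^2}\le M,\qquad \int n_1\,dx=0,\qquad \varepsilon:=\|u_0\|_\Sigma\le\varepsilon_0 .
$$

*Then the solution of (Z) is global and*

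$$
|u(t,x)|\le \frac{C\varepsilon}{1+|t|+|x|}. \tag{1.2}
$$

*Moreover, there are $(u_\pm,N_\pm)\in H^1\times L^2$ such that, for $\pm t\ge0$,*

$$
\|u(t)-e^{it\Delta/2}u_\pm\|_{H^1}\le C\varepsilon\langle t\rangle^{-1/2+5\delta},\qquad
\|N(t)-e^{-it|\nabla|}N_\pm\|_{L^2}\le C\varepsilon^2\langle t\rangle^{-1+\delta}. \tag{1.3}
$$

For data with this localization, $\int n_1=0$ is exactly the finite-energy condition $N(0)\in L^2$. The rate $t^{-1}$ in (1.2) is optimal whenever $u_0\ne0$, because $u$ approaches a nonzero free solution. The wave data need not be small.

**Theorem 2.** *For every $c\in(0,1)$, the system (Z) on $\mathbb R^2$ has smooth finite-energy solitary waves of speed $c$. For every $s\ge0$ and $\eta>0$, one of these waves satisfies $u\neq0$ and*

$$
\|u(0)\|_{H^s}+\|N(0)\|_{H^s}<\eta .
$$

*Hence small-data scattering fails in the energy space and in every $H^s\times H^s$.*

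The analogue of Theorem 1 is false on $\mathbb R$. This is shown, as $c\to1$, by the classical solitons

$$
u=\sqrt{1-c^2}\,\operatorname{sech}(x-ct)\,e^{i(cx+(1-c^2)t/2)},\qquad n=-\operatorname{sech}^2(x-ct).
$$

### Method

The starting point is an idea from Ginibre and Velo's paper [9] on the three-dimensional wave–Schrödinger system, which they adapted from Shimomura [18]. In the variable $y=x/t$, a free wave concentrates near $|y|=1$ and has high frequency. They split it at a time-dependent frequency $t^{\beta_0}$. They then cancel the high-frequency part in the Schrödinger equation by a corrector obtained by *inverting the Laplacian*.

In [9] this improves an approximate solution at $t=\infty$. We apply it to the true solution, forward in time, with $\beta_0=5/9$. Above frequency $t^{5/9}$ the amplitude equals a corrector of this type plus a small error. Below that frequency we integrate in time. This gives the sharp decay (Step 4 of Section 5).

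The corrector is effective because the rescaled wave is a subcritical form perturbation of $-\Delta$ (Lemma 4.2). This also removes the need for small wave data. We use the Morawetz conformal energy, the pseudoconformal energy, and one commutation with the scaling field of Klainerman's vector field method. The combination of sharp decay with slowly growing weighted norms follows Hayashi and Naumkin [14].

## 2. Preliminaries

All functions live on $\mathbb R^2$. We write

$$
\|\cdot\|=\|\cdot\|_{L^2},\quad (f,g)=\int f\bar g,\quad \langle y\rangle=(1+|y|^2)^{1/2},\quad \Omega=y_1\partial_2-y_2\partial_1,\quad U(\sigma)=e^{i\sigma\Delta/2}.
$$

**A dot denotes $t\partial_t$ at fixed $y$.** Implicit constants may always depend on $\delta$.

We use the standard inequalities

$$
\|f\|_4^2\lesssim\|f\|\|\nabla f\|,\qquad \|f\|_\infty^2\lesssim\|f\|\|f\|_{H^2},\qquad \|\nabla f\|_4^2\lesssim\|f\|_\infty\|\Delta f\|, \tag{2.1}
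$$

$$
\|f\|_\infty\lesssim\|f\|_{H^{1+\delta}},\qquad \|fg\|_{H^1}+\|g\nabla f\|\lesssim\|f\|_{H^{1+\delta}}\|g\|_{H^1}. \tag{2.2}
$$

Let $1=\sum_{\lambda=1,2,4,\dots}P_\lambda$ be an inhomogeneous Littlewood–Paley decomposition. If $\hat f$ is supported in $|\xi|\le2\lambda$, then

$$
\|U(\sigma)f\|_\infty\lesssim\lambda\|f\|,\qquad \|U(\sigma)f\|_\infty\lesssim(1+\lambda^2|\sigma|)\|f\|_\infty. \tag{2.3}
$$

The first bound is Bernstein's inequality. For the second, scale to $\lambda=1$ and put $L=1+|\sigma|$. The frequency-localized kernel $G$ of $U(\sigma)$ satisfies $\|G\|_1\lesssim L\|G\|+L^{-1}\||y|^2G\|\lesssim L$.

We use the following local theory (Ozawa–Tsutsumi [16], Ginibre–Tsutsumi–Velo [8]). The system (Z) is locally well posed for $(u,n,\partial_tn)\in H^2\times H^1\times L^2$, with an existence time depending only on the norm of the data. Higher regularity in $H^k\times H^{k-1}\times H^{k-2}$ persists on the same interval.

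Schwartz data give solutions that are smooth in time with values in $\mathcal S$. Indeed, all derivatives of $n$ are bounded on compact time intervals, so $L^2$ estimates for $x^\alpha\partial^\beta u$ and induction on $|\alpha|$ give $u\in\mathcal S$. The wave propagators also preserve $\mathcal S$.

Until the end of Section 6 we assume that the data are Schwartz and that $\varepsilon\le1$. By time reversal it suffices to work forward in time. By time translation **we place the data at $t=1$**.

## 3. Self-similar variables

Define $w$ and $W$ by

$$
u(t,x)=(it)^{-1}e^{i|x|^2/2t}\,w(t,x/t),\qquad W(t,y)=t^2n(t,ty). \tag{3.1}
$$

The Schrödinger equation becomes

$$
it\dot w=Hw,\qquad H=-\tfrac12\Delta+W. \tag{3.2}
$$

We introduce a potential for the wave, after removing its dipole moment. By (Z), $\int\partial_tn\,dx=0$ for all times, and $p=\int x\,\partial_tn\,dx$ is constant, with $|p|\lesssim M$. Let

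$$
\gamma(y)=(2\pi)^{-1}e^{-|y|^2/2},\qquad \gamma_t(x)=t^{-2}\gamma(x/t),\qquad q=p\cdot\nabla\gamma .
$$

The Schwartz function $\nu=\partial_tn+p\cdot\nabla\gamma_t$ has vanishing moments of orders $0$ and $1$. Put $\phi=(-\Delta)^{-1}\nu$. Taylor expansion of the logarithmic kernel gives $\partial^\alpha\phi=O(\langle x\rangle^{-2-|\alpha|})$. Since $\partial_t\gamma_t=t\Delta\gamma_t$, we have

$$
\partial_tn=-\Delta\phi-p\cdot\nabla\gamma_t,\qquad \partial_t\phi=-n-|u|^2-t\,p\cdot\nabla\gamma_t .
$$

Set $\Phi(t,y)=t\phi(t,ty)$ and

$$
a=(1+y\cdot\nabla)\Phi-W,\qquad B=yW-\nabla\Phi. \tag{3.3}
$$

The chain rule gives

$$
\dot W=\nabla\cdot B-q,\qquad \dot\Phi=a-|w|^2-q. \tag{3.4}
$$

The coefficients of this system and the function $q$ do not depend on $t$.

Call a real pair $(W,\Phi)$ *admissible* if $W\in\mathcal S$ and $\partial^\alpha\Phi=O(\langle y\rangle^{-2-|\alpha|})$ for all $\alpha$. Our pair and its time derivatives are admissible, locally uniformly in $t$. This justifies the integrations by parts below. For any admissible pair, define $a,B$ by (3.3) and set

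$$
\mathcal E(W,\Phi)=\|\Phi\|+\big(\|a\|^2+\|B\|^2+\|\Omega\Phi\|^2\big)^{1/2}.
$$

**Lemma 3.1.** *At $t=1$,*

$$
\mathcal E(W,\Phi)+\mathcal E(\dot W,\dot\Phi)+\|N\|\lesssim M,\qquad
\|\langle y\rangle w\|_{H^1}+\|\dot w\|_{H^1}+\|\langle y\rangle\dot w\|\lesssim M\varepsilon .
$$

*Proof.* At $t=1$ we have $\|\hat\nu\|_{H^3}\lesssim M$, $\hat\nu(0)=0$ and $\nabla\hat\nu(0)=0$. Since $H^3\subset C^{1,1/2}$, it follows that $|\hat\nu|\lesssim M|\xi|^{3/2}$ and $|\nabla\hat\nu|\lesssim M|\xi|^{1/2}$.

For $|\beta|\le|\alpha|\le2$,

$$
|\partial^\beta(\xi^\alpha|\xi|^{-2}\hat\nu)|\lesssim\sum_{k=0}^2\max(1,|\xi|^{k-2})\,|\nabla^k\hat\nu| .
$$

The right side has $L^2$ norm $O(M)$. Hence $\sum_{j\le2}\|\langle y\rangle^j\nabla^j\Phi\|\lesssim M$.

For any admissible pair, $\mathcal E(W,\Phi)\lesssim\|\langle y\rangle W\|+\|\Phi\|+\|\langle y\rangle\nabla\Phi\|$. At $t=1$,

$$
W=n_0,\qquad \dot W=(2+y\cdot\nabla)n_0+n_1,\qquad \dot\Phi=(1+y\cdot\nabla)\Phi-n_0-|u_0|^2-q .
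$$

This bounds both $\mathcal E$ terms. The bound on $N$ follows from $|\hat n_1(\xi)|\lesssim M|\xi|$ and $\|n_0\|+\|n_1\|\lesssim M$.

Finally, $w(1)=ie^{-i|y|^2/2}u_0$, so $\|w(1)\|_\Sigma\lesssim\varepsilon$. The second estimate follows from $\dot w(1)=-i(-\frac12\Delta+n_0)w(1)$ and (2.2). ∎

## 4. The wave component

**Lemma 4.1 (conformal energy).** *Let $(W,\Phi)$ be a smooth family of admissible pairs on $[1,T]$. Suppose that*

$$
\dot W=\nabla\cdot B+f,\qquad\dot\Phi=a+g,\qquad \|\langle y\rangle f\|+\|\langle y\rangle g\|_{H^1}\le At^\delta .
$$

*Then $\mathcal E(W,\Phi)(t)\lesssim\big(\mathcal E(W,\Phi)(1)+A\big)t^\delta$.*

*Proof.* Write $D=1+y\cdot\nabla$. This operator is skew-symmetric on $L^2(\mathbb R^2)$ and commutes with $\Omega$. We have

$$
\begin{aligned}
\dot a&=Da-\nabla\cdot B+(Dg-f),\\
\dot B&=y\,\nabla\cdot B-\nabla a+(yf-\nabla g),\\
\Omega\dot\Phi&=\Omega a+\Omega g .
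\end{aligned}
$$

Let $E^2=\|a\|^2+\|B\|^2+\|\Omega\Phi\|^2$. The terms of $\frac12t\partial_tE^2$ that do not involve $f$ or $g$ add up to

$$
(y\cdot B,\nabla\cdot B)+(\Omega\Phi,\Omega a). \tag{4.1}
$$

Put $\zeta=y_1+iy_2$. The real part of the identity $\int\partial_\zeta\big(\bar\zeta(B_1+iB_2)^2\big)\,dy=0$ is

$$
\int(y\cdot B)\,\nabla\cdot B=\int(y_1B_2-y_2B_1)(\partial_1B_2-\partial_2B_1).
$$

By (3.3), the two factors on the right are $-\Omega\Phi$ and $-\Omega W$. Thus (4.1) equals

$$
(\Omega\Phi,\Omega(W+a))=(\Omega\Phi,D\Omega\Phi)=0 .
$$

It follows that $|t\partial_tE^2|\lesssim At^\delta E$, and so $E(t)\lesssim E(1)+At^\delta$. Integrating $\|\dot\Phi\|\le E+At^\delta$ against $dt/t$ bounds $\|\Phi\|$. ∎

For a real function $V$, let $[V]$ be the least constant such that

$$
\Big|\int V|\varphi|^2\Big|\le[V]\,\|\varphi\|^{1/2}\|\varphi\|_{H^1}^{3/2}\qquad\text{for all }\varphi\in H^1. \tag{4.2}
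$$

For $\lambda\ge1$, put $\|\varphi\|_{(\lambda)}^2=\lambda^2\|\varphi\|^2+\|\nabla\varphi\|^2$. The right side of (4.2) is at most $[V]\lambda^{-1/2}\|\varphi\|_{(\lambda)}^2$. A Hermitian form has the same norm as its quadratic form, so

$$
\Big|\int V\varphi\bar\psi\Big|\le[V]\,\lambda^{-1/2}\|\varphi\|_{(\lambda)}\|\psi\|_{(\lambda)}\qquad(\lambda\ge1). \tag{4.3}
$$

Define

$$
\|V\|_{\mathcal V}=[V]+\|V\|_{H^{-1}}+\|\langle y\rangle V\|_{L^2(|y|\ge2)} .
$$

**Lemma 4.2.** *Every admissible pair satisfies $\|W\|_{\mathcal V}\lesssim\mathcal E(W,\Phi)$.*

*Proof.* Write $\mathcal E=\mathcal E(W,\Phi)$. By (3.3),

$$
(1-|y|^2)W=\Phi-a-y\cdot B .
$$

Let $\chi$ be a smooth cutoff supported in $\frac12<|y|<2$ and equal to $1$ near $|y|=1$. The identity gives $\|\langle y\rangle(1-\chi)W\|\lesssim\mathcal E$, which controls the exterior norm. Also,

$$
\chi W=\nabla\cdot(\chi y\Phi)-(\chi+y\cdot\nabla\chi)\Phi-\chi a .
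$$

Hence $W=\nabla\cdot(\chi y\Phi)+V_0$ with $\|V_0\|\lesssim\mathcal E$. This controls the $H^{-1}$ norm. By (2.1), it also gives $[V_0]\lesssim\mathcal E$.

For the divergence term we use polar coordinates $y=r\omega$. For $r\ge\frac12$, integration along rays gives

$$
\int_{S^1}|\varphi(r\omega)|^2d\omega\le4\|\varphi\|\|\nabla\varphi\| .
$$

The Sobolev inequality on the circle gives

$$
\int_0^\infty\sup_\omega|\Phi(r\omega)|^2\,r\,dr\lesssim\|\Phi\|^2+\|\Omega\Phi\|^2 .
$$

Together these imply $\|\chi\Phi\varphi\|\lesssim\mathcal E\|\varphi\|^{1/2}\|\nabla\varphi\|^{1/2}$. Therefore

$$
\Big|\int\chi\Phi\,y\cdot\nabla|\varphi|^2\Big|\lesssim\mathcal E\,\|\varphi\|^{1/2}\|\nabla\varphi\|^{3/2}. \qquad∎
$$

## 5. Sharp decay for the Schrödinger equation

The main estimate is linear and requires no smallness.

**Proposition 5.1.** *Let $W,w\in C^\infty([1,T];\mathcal S)$ solve (3.2), with $W$ real. Suppose that on $[1,T]$*

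$$
\|W\|_{\mathcal V}+\|\dot W\|_{\mathcal V}+\|\ddot W\|_{H^{-1}}\le Kt^\delta,\qquad \|W\|\le Kt. \tag{5.1}
$$

*Put $z=\langle y\rangle w$, $\rho=|w|^2$, and*

$$
\eta=\|z(1)\|_{H^1}+\|\dot w(1)\|_{H^1}+\|\dot z(1)\| .
$$

*Then, with constants depending only on $K$ and $\delta$,*

$$
\|z\|_\infty\lesssim\eta,\qquad \|z\|_{H^1}\lesssim\eta\,t^{2\delta},\qquad\|\dot z\|\lesssim\eta\,t^{-1/2+5\delta}, \tag{5.2}
$$

$$
\|\langle y\rangle\rho\|_{H^1}+\|\langle y\rangle\dot\rho\|_{H^1}\lesssim\eta^2t^\delta. \tag{5.3}
$$

The exponent in (5.3) is the same as in (5.1), which is what closes the nonlinear argument. Steps 1–3 below lose multiples of $\delta$. Steps 4–6 remove that loss.

*Proof.* By linearity we may take $\eta=1$. Then $\|w(t)\|\le1$ by conservation of the $L^2$ norm. Put $\theta=\dot w$ and

$$
X(t)=1+\sup_{[1,t]}\|w\|_{H^1},\qquad Y(t)=1+\sup_{[1,t]}\|\theta\|_{H^1}.
$$

### Step 1. The energy of $w$

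Equation (3.2) gives

$$
t\partial_t\Big(\tfrac12\|\nabla w\|^2+\int W|w|^2\Big)=\int\dot W|w|^2. \tag{5.4}
$$

Integrate against $dt/t$ and use (4.2). This gives $X^2\lesssim1+t^\delta X^{3/2}$, hence

$$
X(t)\lesssim t^{2\delta}. \tag{5.5}
$$

### Step 2. The energy of $\theta$

By (3.2), (4.3) with $\lambda=1$, and (5.5),

$$
t\|\theta\|^2=|(Hw,\theta)|\lesssim t^{3\delta}\|\theta\|_{H^1}. \tag{5.6}
$$

Inserting this into (4.2) gives

$$
\Big|\int W|\theta|^2\Big|+\Big|\int\dot W|\theta|^2\Big|\lesssim t^{\delta+(3\delta-1)/4}\,Y^{7/4}\le Y^{7/4}. \tag{5.7}
$$

Differentiating (3.2), we get

$$
it(\dot\theta+\theta)=H\theta+\dot Ww. \tag{5.8}
$$

Define

$$
e=(H\theta,\theta)+2\operatorname{Re}(\dot Ww,\theta).
$$

By (5.8), $\operatorname{Re}(H\theta+\dot Ww,\dot\theta+\theta)=0$. It follows that

$$
\dot e+2e=3\int\dot W|\theta|^2+2\int(\dot W+\ddot W)\operatorname{Re}(w\bar\theta). \tag{5.9}
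$$

We have $|e(1)|\lesssim1$. Since $\dot e+2e=t^{-1}\partial_t(t^2e)$, the quantity $|e(t)|$ is at most $|e(1)|$ plus the supremum on $[1,t]$ of the absolute value of the right side of (5.9). Using (5.6), (5.7) and the $H^{-1}$ bounds in (5.1), we obtain

$$
Y^2\lesssim Y^{7/4}+t^\delta\sup_{[1,t]}\|w\bar\theta\|_{H^1}.
$$

By Young's inequality,

$$
Y(t)^2\lesssim1+t^\delta\sup_{[1,t]}\|w\bar\theta\|_{H^1}. \tag{5.10}
$$

We first estimate this product crudely. By (3.2), (5.1) and (2.1),

$$
\|w\|_{H^2}\lesssim1+t\|\theta\|+t\|w\|_{H^2}^{1/2},
$$

so $\|w\|_{H^2}\lesssim t^2Y$. Interpolating with (5.5) gives $\|w\|_{H^{1+\delta}}\lesssim t^{4\delta}Y^\delta$. Then (2.2) and (5.10) yield $Y^2\lesssim t^{5\delta}Y^{1+\delta}$. Consequently

$$
Y(t)\lesssim t^{6\delta},\qquad\|w\|_\infty\lesssim t^{5\delta}. \tag{5.11}
$$

### Step 3. The weight

Note that $\dot z=\langle y\rangle\theta$. Equation (5.8) gives

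$$
\partial_t\big(t^2\|\dot z\|^2\big)=2\operatorname{Im}\int\bar\theta\,y\cdot\nabla\theta+2\operatorname{Im}\int\langle y\rangle^2\dot Ww\bar\theta .
$$

The first term is $O(t^{6\delta}\|\dot z\|)$. Split the second with a smooth compactly supported cutoff equal to $1$ on $|y|\le2$. By (4.3), the inner part is $O(t^\delta XY)=O(t^{9\delta})$. The outer part is bounded by a constant times

$$
\|\langle y\rangle\dot W\|_{L^2(|y|\ge2)}\,\|w\|_\infty\,\|\dot z\|\lesssim t^{6\delta}\|\dot z\| .
$$

Thus $\Gamma=1+t^2\|\dot z\|^2$ satisfies

$$
\partial_t\Gamma\lesssim t^{9\delta}+t^{6\delta-1}\Gamma^{1/2}\lesssim t^{9\delta}+t^{3\delta-2}\Gamma .
$$

Gronwall's inequality gives $\Gamma\lesssim t^{1+9\delta}$. Hence

$$
\|\theta\|\le\|\dot z\|\lesssim t^{-1/2+5\delta},\qquad\|z\|\lesssim1, \tag{5.12}
$$

where the last bound follows by integration in time.

The equation for $z$ is

$$
it\dot z=Hz+R,\qquad R=\nabla\langle y\rangle\cdot\nabla w+\tfrac12(\Delta\langle y\rangle)w,\qquad\|R\|\lesssim t^{2\delta}. \tag{5.13}
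$$

It implies

$$
t\partial_t(Hz,z)=\int\dot W|z|^2-2\operatorname{Re}(R,\dot z).
$$

The last term is $O(t^{-1/2+7\delta})$, which is integrable against $dt/t$. The argument of Step 1 therefore gives

$$
\|z\|_{H^1}\lesssim t^{2\delta}. \tag{5.14}
$$

### Step 4. The corrector and the uniform bound

We prove that

$$
\|P_\lambda z(t)\|_\infty\lesssim\lambda^{-1/20}\qquad\text{for all dyadic }\lambda\ge1\text{ and all }t\in[1,T]. \tag{5.15}
$$

For $\lambda=1$ this follows from (5.12). Let $\lambda\ge2$, and put $F=Wz+R$. We claim that

$$
\|P_\lambda F\|_\infty\lesssim\lambda^{3/2+\delta}\,t^{3\delta}. \tag{5.16}
$$

The contribution of $R$ is $O(\lambda t^{2\delta})$, by Bernstein's inequality. For $Wz$, let $\lambda^2k(\lambda\,\cdot)$ be the kernel of $P_\lambda$, with $k\in\mathcal S$ real. Fix $y_0$ and set

$$
\varphi(y)=\langle\lambda(y_0-y)\rangle^{-3}z(y),\qquad \psi(y)=\langle\lambda(y_0-y)\rangle^{3}\,k(\lambda(y_0-y)).
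$$

Then $P_\lambda(Wz)(y_0)=\lambda^2\int W\varphi\psi$. By scaling, $\|\psi\|_{(\lambda)}\lesssim1$. The Hölder and Sobolev inequalities give

$$
\|\varphi\|_{(\lambda)}\lesssim\|\nabla z\|+\lambda\|\varphi\|\lesssim\|\nabla z\|+\lambda^\delta\|z\|_{2/\delta}\lesssim\lambda^\delta t^{2\delta}.
$$

Now (4.3) proves (5.16).

Inverting the Laplacian in (5.13), we write

$$
P_\lambda z=h_\lambda+r_\lambda,\qquad h_\lambda=2\Delta^{-1}P_\lambda F,\qquad r_\lambda=-2it\,\Delta^{-1}P_\lambda\dot z .
$$

The term $h_\lambda$ is the counterpart of the corrector in [9, (3.31)]. Put $t_\lambda=\lambda^{9/5}$.

*Case $t\le t_\lambda$.* By (5.16) and (5.12),

$$
\|h_\lambda\|_\infty\lesssim\lambda^{-1/2+7\delta},\qquad \lambda\|r_\lambda\|\lesssim\lambda^{-1}t^{1/2+5\delta}\le\lambda^{-1/10+9\delta}. \tag{5.17}
$$

Bernstein's inequality gives (5.15).

*Case $t>t_\lambda$.* Duhamel's formula for $i\partial_tz=t^{-2}(-\frac12\Delta z+F)$ reads

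$$
P_\lambda z(t)=U\big(\tfrac1{t_\lambda}-\tfrac1t\big)(h_\lambda+r_\lambda)(t_\lambda)-i\int_{t_\lambda}^tU\big(\tfrac1s-\tfrac1t\big)P_\lambda F(s)\,\frac{ds}{s^2}.
$$

All arguments of $U$ lie in $[0,\lambda^{-9/5}]$, so the second bound in (2.3) costs a factor $\lambda^{1/5}$. Apply it to $h_\lambda$ and $P_\lambda F$, and apply the first bound in (2.3) to $r_\lambda$. By (5.16) and (5.17),

$$
\|P_\lambda z(t)\|_\infty\lesssim\lambda^{\frac15-\frac12+7\delta}+\lambda^{-\frac1{10}+9\delta}+\lambda^{\frac15+\frac32+\delta}\,t_\lambda^{-1+3\delta}\lesssim\lambda^{-\frac1{10}+9\delta}.
$$

This proves (5.15). Summing over $\lambda$ gives $\|z\|_\infty\lesssim1$, which completes (5.2).

### Step 5. A product estimate without loss

We show that

$$
I:=\|\theta\nabla z\|\lesssim1. \tag{5.18}
$$

Put $z^-=\sum_{\lambda\le t^{1/4}}P_\lambda z$ and $z^+=z-z^-$. By (5.15),

$$
\|\nabla z^-\|_\infty\lesssim t^{1/4},\qquad\|z^+\|_\infty\lesssim t^{-1/80}.
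$$

From (5.12), (5.13), $\|W\|\lesssim t$ and $\|z\|_\infty\lesssim1$, we get $\|z\|_{H^2}\lesssim t$. Interpolating with (5.14) gives

$$
\|z\|_{H^{1+\delta}}+\|z^+\|_{H^{1+\delta}}\lesssim t^{3\delta}.
$$

By (2.2), (5.11) and (5.12), we obtain the preliminary bounds

$$
I+\|z\theta\|_{(\sqrt t)}+\|z^+\theta\|_{(\sqrt t)}\lesssim t^{9\delta}. \tag{5.19}
$$

Write $I^2=\operatorname{Re}\int|\theta|^2\nabla z\cdot\nabla(\overline{z^-}+\overline{z^+})$. Integrate the second part by parts and use $\Delta z=2(Wz+R-it\dot z)$. This gives $I^2=\operatorname{Re}(I_1-I_2-2I_3-2I_4)$, where

$$
\begin{aligned}
I_1&=\int|\theta|^2\,\nabla z\cdot\nabla\overline{z^-},&
I_2&=\int\overline{z^+}\,\nabla z\cdot\nabla|\theta|^2,\\
I_3&=\int(R-it\dot z)\,\overline{z^+}\,|\theta|^2,&
I_4&=\int W\,(z\theta)\,\overline{z^+\theta}.
\end{aligned}
$$

We estimate these with (5.11)–(5.13) and (5.19). For $I_3$ we also use (2.1), and for $I_4$ we use (4.3) with $\lambda=\sqrt t$:

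$$
\begin{aligned}
|I_1|&\le I\,\|\theta\|\,\|\nabla z^-\|_\infty\lesssim t^{-1/4+14\delta},\\
|I_2|&\le2\|z^+\|_\infty\,I\,\|\nabla\theta\|\lesssim t^{-1/80+15\delta},\\
|I_3|&\lesssim t^{1/2+5\delta}\,\|z^+\|_\infty\|\theta\|\|\nabla\theta\|\lesssim t^{-1/80+16\delta},\\
|I_4|&\lesssim t^{\delta}\,t^{-1/4}\,t^{18\delta}.
\end{aligned}
$$

Since $\delta\le10^{-4}$, all four terms are bounded. This proves (5.18).

### Step 6. Recovering the exponent $\delta$

By $\|z\|_\infty\lesssim1$ and (5.18),

$$
\|\rho\|_{H^1}\lesssim\|\langle y\rangle\rho\|_{H^1}\lesssim X,\qquad \|w\bar\theta\|_{H^1}\lesssim\|z\bar\theta\|_{H^1}\lesssim Y. \tag{5.20}
$$

Integrate (5.4) again, now using the $H^{-1}$ bounds on $W$ and $\dot W$. This gives $X^2\lesssim1+t^\delta X$. Likewise, (5.10) gives $Y^2\lesssim1+t^\delta Y$. Hence $X+Y\lesssim t^\delta$.

Since $\langle y\rangle\dot\rho=2\operatorname{Re}(z\bar\theta)$, the estimate (5.3) follows from (5.20). ∎

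## 6. Proof of Theorem 1

### The bootstrap

Let $[1,T^*)$ be the maximal interval of existence. Consider the continuous function

$$
\mathcal A(t)=t^{-\delta}\big(\mathcal E(W,\Phi)+\mathcal E(\dot W,\dot\Phi)\big)+\|N(t)\| .
$$

Suppose that $\mathcal A\le K$ on $[1,T]$, where $T<T^*$ and $K\ge M$.

Differentiating (3.4) gives

$$
\ddot W=\nabla\cdot\dot B,\qquad\ddot\Phi=\dot a-\dot\rho. \tag{6.1}
$$

Here $\dot a$ and $\dot B$ are the quantities (3.3) associated with the pair $(\dot W,\dot\Phi)$. In particular, $\|\ddot W\|_{H^{-1}}\le\mathcal E(\dot W,\dot\Phi)$. Also, $\|W\|=t\|n\|\le Kt$. Applying Lemma 4.2 to both pairs shows that (5.1) holds with $K$ replaced by a fixed multiple of $K$.

By Lemma 3.1, Proposition 5.1 applies with $\eta\lesssim M\varepsilon$. It gives

$$
\|\langle y\rangle\rho\|_{H^1}+\|\langle y\rangle\dot\rho\|_{H^1}\le C(K,\delta)\,\varepsilon^2t^\delta .
$$

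By (1.1) and (3.1), it follows that

$$
\big\|\partial_t\big(e^{it|\nabla|}N\big)\big\|=\|\nabla|u|^2\|=t^{-2}\|\nabla\rho\|\le C(K,\delta)\,\varepsilon^2t^{-2+\delta}. \tag{6.2}
$$

Apply Lemma 4.1 to (3.4) with $(f,g)=(-q,-\rho-q)$, and to (6.1) with $(f,g)=(0,-\dot\rho)$. Together with (6.2) and Lemma 3.1, this yields

$$
\mathcal A(t)\le C_1M+C_2(K,\delta)\,\varepsilon^2\qquad\text{on }[1,T].
$$

The constant $C_1\geq1$ depends only on $\delta$, and we may assume $\mathcal A(1)\le C_1M$.

Choose $K=3C_1M$. Then choose $\varepsilon_0\le1$ so that $C_2\varepsilon_0^2\le C_1M$. The assumption $\mathcal A\le K$ now implies $\mathcal A\le\frac23K$. By continuity, $\mathcal A\le K$ on $[1,T^*)$. Thus (5.2) and (6.2) hold on this whole interval. From now on, constants depend on $M$ and $\delta$.

### Decay and global existence

By (3.1) and (5.2),

$$
|u(t,x)|\le\frac{\|z(t)\|_\infty}{t\langle x/t\rangle}\lesssim\frac{\varepsilon}{t+|x|}. \tag{6.3}
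$$

Let $J=\|\partial_tu\|+(\|\nabla n\|^2+\|\partial_tn\|^2)^{1/2}$. The $L^2$ estimate for $\partial_tu$, the wave energy estimate and (2.1) give

$$
\partial_tJ\le\|\partial_tn\|\|u\|_\infty+\|\Delta|u|^2\|\lesssim\|u\|_\infty\big(J+\|\Delta u\|\big).
$$

Moreover,

$$
\|\Delta u\|\le2\|\partial_tu\|+2\|n\|\|u\|_\infty\lesssim J+1 .
$$

Gronwall's inequality bounds the $H^2\times H^1\times L^2$ norm on bounded time intervals, uniformly over the data considered. Hence $T^*=\infty$.

### Scattering

By (6.2), for $t'\ge t\ge1$,

$$
\|e^{it'|\nabla|}N(t')-e^{it|\nabla|}N(t)\|\lesssim\varepsilon^2t^{-1+\delta}. \tag{6.4}
$$

Let $v(t)=U(-t)u(t)$. The explicit kernel of $U(t)$ and (3.1) give $\hat v(t)=U(1/t)w(t)$, for the unitary Fourier transform. We have

$$
yU(\sigma)=U(\sigma)(y-i\sigma\nabla),\qquad\|(U(\sigma)-1)g\|\lesssim|\sigma|^{1/2}\|\nabla g\| .
$$

Therefore

$$
\|\langle y\rangle(\hat v-w)\|\lesssim t^{-1/2}\|z\|_{H^1}\lesssim\varepsilon t^{-1/2+2\delta}.
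$$

Integrating the bound on $\dot z$ in (5.2) gives $\|z(t')-z(t)\|\lesssim\varepsilon t^{-1/2+5\delta}$. Hence

$$
\|v(t')-v(t)\|_{H^1}\lesssim\varepsilon t^{-1/2+5\delta}. \tag{6.5}
$$

After undoing the time translation, (6.3)–(6.5) give (1.2) and (1.3) for Schwartz data.

### General data

Approximate the data, in the norms of Theorem 1, by Schwartz data satisfying the same hypotheses. The mean-zero condition is restored by subtracting a small multiple of $\gamma$. The norm bounds are restored by multiplying by constants tending to $1$.

The approximating solutions are uniformly bounded in $H^2\times H^1\times L^2$ on bounded time intervals. By the local theory, the solution with the limiting data is global and is their limit in that space. The functions $N(t)$ converge in $L^2$, by Duhamel's formula for (1.1) and the bound $\||\nabla|^{-1}n_1\|\lesssim\|\langle x\rangle^3n_1\|$ for mean-zero $n_1$. Thus (6.3)–(6.5) pass to the limit. ∎

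## 7. Proof of Theorem 2

We use Weinstein's variational method [19]. A similar nonlocal problem arises for Davey–Stewartson standing waves [5]. The point here is that the mass tends to zero at the sonic speed.

For $0<c<1$, let $T_c$ be the Fourier multiplier with symbol

$$
\frac{|\xi|^2}{|\xi|^2-c^2\xi_1^2}\in\Big[1,\frac1{1-c^2}\Big].
$$

For real $\psi\in H^1$, put $\mathcal D(\psi)=(T_c\psi^2,\psi^2)$, and define

$$
\kappa_c=\sup_{\psi\ne0}\frac{\mathcal D(\psi)}{\|\psi\|^2\|\nabla\psi\|^2}.
$$

By (2.1), $\kappa_c$ is finite. As $c\uparrow1$, the symbol increases to $|\xi|^2/\xi_2^2$, which is not locally integrable. Testing with a Gaussian and using monotone convergence, we obtain

$$
\kappa_c\to\infty\qquad\text{as }c\uparrow1. \tag{7.1}
$$

**The supremum is attained.** The quotient is invariant under dilations and under multiplication by constants. So we may take a maximizing sequence with $\|\psi_k\|=\|\nabla\psi_k\|=1$. Its $L^4$ norms are bounded below. By Lions' lemma [15], after translations and passage to a subsequence, $\psi_k\rightharpoonup\psi\ne0$ in $H^1$.

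Put $r_k=\psi_k-\psi$. Local compactness gives $\psi r_k\to0$ strongly and $r_k^2\rightharpoonup0$ weakly in $L^2$. Hence

$$
\mathcal D(\psi_k)=\mathcal D(\psi)+\mathcal D(r_k)+o(1).
$$

With $\alpha=\|\psi\|^2$ and $\beta=\|\nabla\psi\|^2$, this implies

$$
1\le\alpha\beta+(1-\alpha)(1-\beta).
$$

Since $\alpha,\beta\in(0,1]$, we get $\alpha=\beta=1$. Thus $\psi_k\to\psi$ in $H^1$, and $\psi$ is a maximizer.

**The solitary waves.** By the Euler–Lagrange equation, $Q=\kappa_c^{-1/2}\psi$ satisfies

$$
(1-\Delta)Q=2(T_cQ^2)Q,\qquad\|Q\|^2=\kappa_c^{-1}.
$$

The right side of the equation lies in $L^{4/3}\subset H^{-1/2}$, so $Q\in H^{3/2}$. Since $H^s$ is an algebra for $s>1$, iteration gives $Q\in H^s$ for all $s$.

For $\mu>0$ and $e_1=(1,0)$, define

$$
\begin{aligned}
u(t,x)&=e^{i(cx_1+(\mu^2-c^2)t/2)}\,\mu\,Q\big(\mu(x-cte_1)\big),\\
n(t,x)&=-\mu^2\,(T_cQ^2)\big(\mu(x-cte_1)\big).
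\end{aligned}
$$

The equation for $Q$ gives the first equation of (Z). The definition of $T_c$ gives $(c^2\partial_1^2-\Delta)n=\Delta|u|^2$, which is the second.

Since $\partial_tn=-c\,\partial_1n$, we have $\|N\|_{H^s}\le2\|n\|_{H^s}$. For fixed $c$, as $\mu\to0$,

$$
\|N(0)\|_{H^s}\to0,\qquad\|u(0)\|_{H^s}\to(1+c^2)^{s/2}\kappa_c^{-1/2}.
$$

By (7.1), both norms become arbitrarily small if we first take $c$ close to $1$ and then take $\mu$ small.

These solutions do not scatter. A fixed positive amount of mass stays in a moving ball of fixed radius. For a free $L^2$ solution, the mass in such a ball tends to zero, by the dispersive estimate and density. ∎

## References

1. H. Added, S. Added, *Existence globale de solutions fortes pour les équations de la turbulence de Langmuir en dimension 2*, C. R. Acad. Sci. Paris 299 (1984).
2. I. Bejenaru, Z. Guo, S. Herr, K. Nakanishi, *Well-posedness and scattering for the Zakharov system in four dimensions*, Anal. PDE 8 (2015).
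3. J. Bourgain, J. Colliander, *On wellposedness of the Zakharov system*, Int. Math. Res. Not. (1996).
4. T. Candy, K. Nakanishi, *Scattering for the 4D Zakharov system below the ground state*, arXiv:2606.19634.
5. R. Cipolatti, *On the existence of standing waves for a Davey–Stewartson system*, Comm. Partial Differential Equations 17 (1992).
6. J. Colliander, G. Staffilani, *Regularity bounds on Zakharov system evolutions*, Electron. J. Differential Equations (2002), no. 75.
7. S. Dong, Z. Guo, K. Li, *Scattering for the Klein–Gordon–Zakharov system in two dimensions*, arXiv:2508.07154.
8. J. Ginibre, Y. Tsutsumi, G. Velo, *On the Cauchy problem for the Zakharov system*, J. Funct. Anal. 151 (1997).
9. J. Ginibre, G. Velo, *Long range scattering and modified wave operators for the Wave-Schrödinger system II*, Ann. Henri Poincaré 4 (2003).
10. J. Ginibre, G. Velo, *Scattering theory for the Zakharov system*, Hokkaido Math. J. 35 (2006); arXiv:math/0504144.
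11. Z. Guo, S. Lee, K. Nakanishi, C. Wang, *Generalized Strichartz estimates and scattering for 3D Zakharov system*, Comm. Math. Phys. 331 (2014).
12. Z. Guo, K. Nakanishi, *Small energy scattering for the Zakharov system with radial symmetry*, Int. Math. Res. Not. (2014).
13. Z. Hani, F. Pusateri, J. Shatah, *Scattering for the Zakharov system in 3 dimensions*, Comm. Math. Phys. 322 (2013); arXiv:1206.3473.
14. N. Hayashi, P. I. Naumkin, *Asymptotics for large time of solutions to the nonlinear Schrödinger and Hartree equations*, Amer. J. Math. 120 (1998).
15. P.-L. Lions, *The concentration-compactness principle in the calculus of variations. The locally compact case, part 2*, Ann. Inst. H. Poincaré Anal. Non Linéaire 1 (1984).
16. T. Ozawa, Y. Tsutsumi, *Existence and smoothing effect of solutions for the Zakharov equations*, Publ. RIMS 28 (1992), 329–361.
17. G. Rialland, *Existence of traveling waves for the two-dimensional Zakharov system*, arXiv:2603.12874.
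18. A. Shimomura, *Modified wave operators for the coupled wave-Schrödinger equations in three space dimensions*, Discrete Contin. Dyn. Syst. 9 (2003).
19. M. I. Weinstein, *Nonlinear Schrödinger equations and sharp interpolation estimates*, Comm. Math. Phys. 87 (1983).
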